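\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\Sp{{\mathbb S}}
\newcommand\LL{{\mathcal L}}
\newcommand\NN{{\mathcal N}}
\newcommand\PP{{\mathcal P}}
\newcommand\XX{{\mathcal X}}
\newcommand\KK{{\mathcal K}}
\newcommand\eps{\varepsilon}
\newcommand\jv{\langle v\rangle}
\newcommand\jvs{\langle v_*\rangle}
\newcommand\Nt{|\hskip-0.04cm|\hskip-0.04cm|}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\title[Heated granular media]{Boltzmann equation for heated granular media: stability uniformly in the inelasticity, and blow-up for large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study inelastic hard spheres heated by a diffusion in velocity, with a constant or velocity-dependent (for instance viscoelastic) restitution coefficient. On the torus, there is a threshold on the inelasticity, independent of the data, below which every spatially homogeneous distribution has a neighbourhood in $L^1_vL^\infty_x(\jv^k)$, $k>2$, that is attracted to the steady state. The neighbourhood does not depend on the inelasticity, and spatial inhomogeneities decay at a rate of order one. We also obtain global solutions for data of large amplitude and, in small periodic boxes, for arbitrary inelasticity. In the whole space, global existence for large data is false: for every constant restitution coefficient smaller than one, and for viscoelastic spheres, some smooth compactly supported data blow up in finite time, with or without heating.
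\end{abstract}

\maketitle

\noindent\textbf{Mathematics Subject Classification}: 35Q20, 76P05, 76T25, 35B44.

\noindent\textbf{Keywords}: inelastic Boltzmann equation; viscoelastic hard spheres; thermal bath; elastic limit; exponential convergence; blow-up.

\tableofcontents

\section{Introduction}

\subsection{The model}
Let $f(t,x,v)\ge0$ be a density of particles with velocity $v\in\R^3$. Unless stated otherwise, $x\in\T^3=\R^3/\mathbb Z^3$. We consider
\begin{equation}\label{eq}
\partial_tf+v\cdot\nabla_xf=Q_\lambda(f,f)+\eps\,\Delta_vf,\qquad f(0)=f_{in}.
\end{equation}
For $u=v-v_*$ and $n\in\Sp^2$ with $r=u\cdot n>0$, the velocities after a collision are
$$
v'=v-\beta n,\qquad v'_*=v_*+\beta n,\qquad \beta=\beta_\lambda(r)=\tfrac12\,r\,(1+e_\lambda(r)).
$$
With $B=4(u\cdot n)_+$, the symmetric collision operator is defined by
$$
\int Q_\lambda(g,h)\,\psi\,dv=\frac12\iiint B\,g_*h\,(\psi'+\psi'_*-\psi-\psi_*)\,dn\,dv_*\,dv .
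$$
This is the normalization of Tristani \cite{T}. The parameter $\lambda\in[0,1]$ measures the inelasticity, and we treat two cases together.
\begin{itemize}
\item \emph{Constant coefficient:} $e_\lambda=1-\lambda$ and $\eps=\lambda$. We then set $\gamma=0$, $a=1$.
\item \emph{Non-constant coefficient:} $e_\lambda(r)=e(\lambda r)$ and $\eps=\lambda^\gamma$. Here $e:\R_+\to[0,1]$ is non-increasing, $re(r)$ is non-decreasing, and $1-e(r)\sim ar^\gamma$ as $r\to0$, with $a,\gamma>0$. Viscoelastic spheres have $\gamma=1/5$.
\end{itemize}
Mass and momentum are conserved, while
\begin{equation}\label{energy}
\frac d{dt}\iint f|v|^2=6\eps\iint f-\iiint ff_*\Psi_\lambda(u)\,dv_*\,dv\,dx,
\end{equation}
where $\Psi_\lambda(u)=2\pi|u|^3\int_0^1(1-e_\lambda(|u|y)^2)\,y^3dy$. In both cases $1-e_\lambda(r)\le C\eps r^\gamma$ for all $r$, and $1-e_\lambda(r)\ge c\eps$ for $r\ge1$. Hence
\begin{equation}\label{Psi}
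c\eps(|u|^2-4)\le\Psi_\lambda\le C\eps|u|^{3+\gamma},\qquad
\frac{\Psi_\lambda}\eps\xrightarrow[\lambda\to0]{}\overline\Psi:=\frac{4\pi a}{4+\gamma}|u|^{3+\gamma}.
\end{equation}
Let $M_\theta=(2\pi\theta)^{-3/2}e^{-|v|^2/2\theta}$. We define $\theta_*$ and $\kappa$ by
$$
V(\theta):=2-\frac13\iint M_\theta M_{\theta*}\overline\Psi=2-2\Big(\frac\theta{\theta_*}\Big)^{\frac{3+\gamma}2},\qquad
\kappa:=-V'(\theta_*)=\frac{3+\gamma}{\theta_*}.
$$

\subsection{Function spaces}
Let $Z$ be $L^\infty(\T^3)$ or one of the algebras $W^{s,1}(\T^3)$, $s\ge3$. For a weight $m(v)$, put
$$
\|h\|_{X(m)}=\int\|h(\cdot,v)\|_Z\,m\,dv,\qquad X_k=X(\jv^k),\qquad \|\cdot\|_k=\|\cdot\|_{X_k}.
$$
For functions of $v$ alone, $\|\cdot\|_k$ is the norm of $L^1_k=L^1(\jv^k)$. On a time interval $[0,T]$ we write
$$
\Nt h\Nt_k=\sup_{[0,T]}\|h\|_k+\int_0^T\|h\|_{k+1}\,dt .
$$
Integrals with values in $X_k$ are taken in $L^1$ and estimated by Minkowski's inequality.

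Let $\XX_k$ be the set of nonnegative $f\in X_k$ with total mass one and total momentum zero, and $\PP_k$ the set of its $x$-independent elements. We set $\theta(h)=\frac13\iint h|v|^2$ and $\bar h=\int h\,dx$, and $\tau_y$ is the translation by $y$ in $x$. Note that
\begin{equation}\label{transl}
\|h-\bar h\|_k\le\sup_y\|h-\tau_yh\|_k\le2\|h-\bar h\|_k .
\end{equation}
A \emph{strong solution} on $[0,T]$, with $x$ in a torus or in $\R^3$, is a nonnegative distributional solution of \eqref{eq} in
\begin{equation}\label{class}
C([0,T];L^1_{x,v}(\jv^2))\cap L^1(0,T;L^\infty_xL^1_v(\jv^3)).
\end{equation}
Strong solutions are unique (Lemma \ref{uniq}).

\subsection{Main and known results}
The homogeneous problem with a constant coefficient was studied in \cite{GPV,BGP}. Mischler and Mouhot \cite{MM} proved that for small $\lambda$ the steady state $G_\lambda$ is unique. They also showed that it attracts a given bounded subset of $L^1_3$ once $\lambda$ is below a threshold depending on that subset. For smooth non-constant coefficients and small $\lambda$, uniqueness of $G_\lambda$ is due to Alonso and Lods \cite{AL}.

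In the inhomogeneous setting, Alonso \cite{A} treated the unheated gas near vacuum, and Alonso, Lods and Tristani \cite{ALT} treated it in a nearly elastic hydrodynamic regime. For \eqref{eq} itself, the best results we know are those of \cite{T}. For small $\lambda$, that paper constructs global solutions near $G_\lambda$ in $W^{s,1}_xL^1_v$, $s>6$, with a stretched exponential weight. The neighbourhood given by the proof depends on $\lambda$. Data near a smooth homogeneous distribution are covered there only for a constant coefficient, and the non-constant case is left open.

\subsubsection{Global solutions}
Our main theorem settles the non-constant case. It needs no regularity of the data and is uniform in $\lambda$.

\begin{theo}\label{main}
Let $k>2$ and $0<\kappa'<\kappa$. There is $\lambda_0>0$ with the following properties.
\begin{itemize}
\item[(i)] For $0<\lambda\le\lambda_0$, equation \eqref{eq} has exactly one stationary solution $G_\lambda\in\PP_k$. Moreover $G_\lambda\to M_{\theta_*}$ in $L^1_k$ as $\lambda\to0$.
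\item[(ii)] For every $g\in\PP_k$ there are $\eta,\alpha,C>0$ such that, for all $\lambda\in(0,\lambda_0]$, each $f_{in}\in\XX_k$ with $\|f_{in}-g\|_k\le\eta$ generates a global strong solution $f\in L^\infty_t(X_k)\cap L^1_{t,loc}(X_{k+1})$. For all $t\ge0$,
\begin{align}
\|f(t)-G_\lambda\|_k&\le Ce^{-\kappa'\eps t}\|f_{in}-G_\lambda\|_k,\label{E1}\\
\|f(t)-\bar f(t)\|_k&\le Ce^{-\alpha t}\|f_{in}-\bar f_{in}\|_k,\label{E2}
\end{align}
and any two such solutions satisfy
\begin{equation}\label{E3}
\|f(t)-\tilde f(t)\|_k\le Ce^{-\kappa'\eps t}\|f_{in}-\tilde f_{in}\|_k .
\end{equation}
\end{itemize}
\end{theo}

Since $\lambda_0$ does not depend on $g$, all homogeneous solutions converge to $G_\lambda$. This goes beyond \cite{MM} even for a constant coefficient. In that case $-\kappa\eps$ is the leading term of the energy eigenvalue computed in \cite{MM}, so $\kappa$ cannot be increased. The condition $k>2$ is the one required for elastic collisions in \cite{GMM}. In contrast with \cite{T}, our constants are not explicit, and convergence is measured with polynomial weights only.

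The next two theorems relax the weak inhomogeneity and the small inelasticity in turn. In both, $Z=L^\infty$ and $k>2$.

\begin{theo}\label{large}
Let $f_{in}\in\XX_k$. Assume that the elastic equation ($\lambda=0$) has a global strong solution $F$ with datum $f_{in}$, continuous in $x$, which converges to a Maxwellian in $X_k$. Assume also that on each bounded time interval $F$ is bounded in $X(e^{b\jv^2})$ for some $b>0$. Then, given $\kappa'<\kappa$, there are $\lambda_1,\alpha,C>0$ such that for $0<\lambda\le\lambda_1$ the solution of \eqref{eq} is global and
$$
\|f(t)-G_\lambda\|_k\le Ce^{-\kappa'\eps t},\qquad\|f(t)-\bar f(t)\|_k\le Ce^{-\alpha t}.
$$
\end{theo}

The hypotheses hold for the continuous large amplitude solutions of Duan, Huang, Wang and Yang \cite{DHWY}, whose data may contain vacuum.

\begin{theo}\label{box}
Fix any $\lambda\in(0,1]$ and $N>0$. There are $L_0,\eta,C>0$ such that the following holds on the torus $\R^3/(L\mathbb Z)^3$ with normalized measure, for $L\le L_0$. Each $f_{in}\in\XX_k$ with $\|f_{in}\|_k\le N$ and $\|f_{in}-\bar f_{in}\|_k\le\eta$ generates a global strong solution, bounded in $X_k$, and
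$$
\|f(t)-\bar f(t)\|_k\le C\,2^{-t}\|f_{in}-\bar f_{in}\|_k .
$$
\end{theo}

\subsubsection{Blow-up}
One would like global strong solutions for all smooth data. In the whole space this is false, however small the inelasticity. Write $\hat x=x/|x|$, and call a function \emph{symmetric} if it is invariant under $(x,v)\mapsto(Ox,Ov)$ for all $O\in SO(3)$.

\begin{theo}\label{blow}
Consider \eqref{eq} for $x\in\R^3$, with any $\eps\ge0$ and any measurable restitution coefficient $e_\lambda$ with values in $[0,1]$ such that
\begin{equation}\label{inel}
1-e_\lambda(r)\ge c_0\min(r,1),\qquad c_0>0 .
\end{equation}
For each $E>0$ there is $C_*=C_*(E,c_0,\eps)$ with the following property. Let $f_{in}$ be a symmetric probability density with $\iint f_{in}|v|^2\le E$ and $\iint f_{in}|x|<\infty$. If, for some $T\in(0,1]$,
\begin{equation}\label{crit}
\iint f_{in}\,(|x|+T\,v\cdot\hat x)\,dx\,dv+C_*T^{3/2}<0,
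\end{equation}
then there is no strong solution on $[0,T]$.

In particular, let $f_1\in C_c^\infty(\R^6)$ be any symmetric probability density with $\iint f_1\,v\cdot\hat x<0$. For small $\ell>0$, the datum $\ell^{-3}f_1(x/\ell,v)$ generates a local strong solution whose lifespan is finite and $O(\ell)$.
\end{theo}

Condition \eqref{inel} holds for every constant coefficient in $[0,1)$, and for viscoelastic spheres with every $\lambda>0$. Singularities were known for the ideal hydrodynamics of unheated granular gases \cite{FMAL,R}. They have also been constructed for elastic kinetic models with very hard potentials \cite{BCG,JSW}. We know of no earlier blow-up result for the inhomogeneous Boltzmann equation of inelastic hard spheres.

Two questions remain open. We do not prove convergence to a steady state when $\lambda$ is not small. We also do not decide whether blow-up occurs on the torus, where the rotational symmetry used in Theorem \ref{blow} is unavailable.

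\subsection{Method of proof}
We linearize around the Maxwellians $M_\theta$, for all $\theta$ in a compact interval, instead of around $G_\lambda$. No information on $G_\lambda$ is then needed in advance. Galilean invariance shows that velocity averages are compact in $x$, uniformly in $\lambda$. This upgrades the strong convergence of the linearized semigroups to a bound in operator norm. The argument adapts the splitting method, and the use of $t\nabla_x+\nabla_v$, from \cite{GMM,T}.

Following \cite{MM}, we separate the energy direction from the others. We obtain a neighbourhood of the curve $(M_\theta)$ that traps solutions and contracts distances. Every homogeneous solution reaches it, because the entropy balance bounds the Fisher information. For steady states and a constant coefficient, this bound appears in \cite{MM}.

The blow-up rests on a multiplier of the type used by Lions and Perthame \cite{LP} for free transport. Its error due to collisions is bounded by the energy dissipation. It follows that the pressure near the origin cannot stop an inward flow.

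\subsection{Outline of the paper}
Section \ref{s2} contains the linear theory. Theorems \ref{main}--\ref{box} are proved in Section \ref{s3}, and Theorem \ref{blow} in Section \ref{s4}.

\section{Properties of the linearized operator}\label{s2}

\subsection{Estimates on the collision operator}
For fixed $(u,n)$, the map $v\mapsto v'$ is a translation. The gain part of $Q_\lambda(g,h)$ therefore equals
$$
\frac12\iint B\,\big[h(v+\beta n)\,g(v+\beta n-u)+g(v+\beta n)\,h(v+\beta n-u)\big]\,du\,dn .
$$
Let $m=\jv^k$ or $m=e^{b\jv^2}$. Collisions do not increase the energy, so $m',m'_*\le mm_*$. Hence, uniformly in $\lambda$,
\begin{equation}\label{bil}
\|Q_\lambda(g,h)\|_{X(m)}\le C\big(\|g\|_{X(\jv m)}\|h\|_{X(m)}+\|g\|_{X(m)}\|h\|_{X(\jv m)}\big).
\end{equation}
This also holds with $Z=L^1(\T^3)$ if $g$ is independent of $x$. The operator $Q_\lambda$ commutes with translations in $v$. By continuity of translations and dominated convergence, $\lambda\mapsto Q_\lambda(g,h)\in X(m)$ is continuous for fixed $g,h\in X(\jv m)$ that are Bochner integrable as $Z$-valued functions of $v$.

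The function $q(r)=re_\lambda(r)$ is Lipschitz by our monotonicity assumptions, and
\begin{equation}\label{q}
0\le q'\le e_\lambda\le1,\qquad\int_0^R(1-q')\,dr=R(1-e_\lambda(R))\le C\eps R^{1+\gamma}.
\end{equation}
We need the following form of Povzner's inequality (compare \cite{GPV,BGP}).

\begin{lem}\label{pov}
For $m=\jv^k$ with $k>2$, uniformly in $\lambda$,
$$
\int B\,(m'+m'_*-m-m_*)\,dn\le-c\,(\jv m+\jvs m_*)+C\,(\jvs m+\jv m_*).
$$
\end{lem}
\begin{proof}
By symmetry assume $|v_*|\le|v|$, and fix a small $\delta>0$. If $\jvs\ge\delta\jv$, all terms are bounded by $C\jv^{k+1}\le C\delta^{-1}\jvs m$, and the inequality is clear.

Otherwise, put $y=u\cdot n/|u|$ and $t=(1+e_\lambda)/2\in[\frac12,1]$. Then
$$
\langle v'\rangle^2=\jv^2\big(1-t(2-t)y^2+O(\delta)\big),\qquad\langle v'_*\rangle^2=\jv^2\big(t^2y^2+O(\delta)\big).
$$
We have $t(2-t)\ge t^2$, and $(1-s)^{k/2}+s^{k/2}\le1-cs(1-s)$ on $[0,1]$. Taking $s=t^2y^2$ gives $m'+m'_*-m\le(-c\,y^2(1-y^2)+O(\delta))\,m$. Integrate in $n$ and choose $\delta$ small.
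\end{proof}

\subsection{A linear estimate}
Fix $k>2$ and $m=\jv^k$. For a probability density $g(v)$, set
$$
\LL_{\lambda,g}h=-v\cdot\nabla_xh+\eps\Delta_vh+2Q_\lambda(g,h).
$$
We have $2Q_\lambda(g,h)=Kh-\nu h$. Here $\nu=4\pi|\cdot|*g$ and $Kh=\int K^vh(v)\,dv$, where the measure $K^v$ is given by
$$
\int\psi\,dK^v=\iint B\,g_*\,(\psi'+\psi'_*-\psi_*)\,dn\,dv_* .
$$
Lemma \ref{pov} gives, with $\Lambda=C\|g\|_{k+1}$,
\begin{equation}\label{lyap}
\int m\,d|K^v|-\nu m+\eps\Delta m\le(\Lambda-c\jv)\,m .
\end{equation}

\begin{lem}\label{lin}
Let $g(t)$ be a family of probability densities with $\Nt g\Nt_k<\infty$. For $h_{in}\in X_k$ and $\sigma\in L^1(0,T;X_k)$, the equation $\partial_th=\LL_{\lambda,g}h+\sigma$ has a unique mild solution with $\Nt h\Nt_k<\infty$. It satisfies
$$
\|h(t)\|_k+c\int_0^t\|h\|_{k+1}\le e^{\int_0^t\Lambda}\Big(\|h_{in}\|_k+\int_0^t\|\sigma\|_k\Big).
$$
The same holds for $Z=L^1(\T^3)$. It also holds if $K$ is replaced by another kernel operator on $L^1_v$ satisfying \eqref{lyap}.
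\end{lem}
\begin{proof}
Let $P$ be the propagator of $\partial_t+v\cdot\nabla_x-\eps\Delta_v+\nu$, and let $P*$ denote its Duhamel integral. Since $\nu$ does not depend on $x$, the Feynman--Kac formula gives $\|Ph\|_Z\le P\|h\|_Z$ pointwise in $v$. Likewise $\|Kh\|_Z\le|K|\,\|h\|_Z$, where $|K|$ has kernel $|K^v|$.

The Picard series of $h=Ph_{in}+P*(Kh+\sigma)$ is thus dominated term by term by the positive series with partial sums
$$
W_0=0,\qquad W_{j+1}=P\|h_{in}\|_Z+P*(|K|W_j+\|\sigma\|_Z).
$$
Integrate the equation of $W_{j+1}$ against $m$, and use $W_j\le W_{j+1}$ and \eqref{lyap}:
$$
\frac d{dt}\|W_{j+1}\|_k+c\|W_{j+1}\|_{k+1}\le\Lambda\|W_{j+1}\|_k+\|\sigma\|_k .
$$
Gronwall's lemma gives existence and the bound. If $h$ is any solution with $\Nt h\Nt_k<\infty$, the same computation applies to its majorant $P\|h_{in}\|_Z+P*(|K|\,\|h\|_Z+\|\sigma\|_Z)$. This gives uniqueness.
\end{proof}

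\subsection{Semigroup decay}
Let $\Theta\subset(0,\infty)$ be a compact interval. For $g=M_\theta$, denote the kernel by $K^v_{\lambda,\theta}$ and the semigroup by $S_{\lambda,\theta}$. Let $\Pi_\theta$ be the projection onto $\mathrm{span}\{M_\theta,v_iM_\theta,|v|^2M_\theta\}$ that preserves total mass, momentum and energy. We use the following result of Gualdani, Mischler and Mouhot \cite[Theorem 4.2]{GMM}: for $k>2$ there are $C,\alpha_0>0$ such that
\begin{equation}\label{GMM}
\|S_{0,\theta}(t)h-\Pi_\theta h\|_{L^1_{x,v}(\jv^k)}\le Ce^{-\alpha_0t}\|h\|_{L^1_{x,v}(\jv^k)} .
\end{equation}
By rescaling $v$ and $t$, the constants are uniform for $\theta\in\Theta$.

\begin{lem}\label{ker}
The measure $K^v_{0,\theta}$ has a density in $L^1_k$. The map $(\lambda,\theta,v)\mapsto K^v_{\lambda,\theta}$ is continuous in $m$-weighted total variation at every point where $\lambda=0$.
\end{lem}
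\begin{proof}
The measure $K^v$ is a translate of the kernel at $v=0$ for the background $M_\theta(\cdot+v)$. That kernel depends boundedly on the background in $L^1_{k+1}$, uniformly in $\lambda$. So it suffices to fix $v=0$ and the background, and to study the laws of $v'$ and $v'_*$ as $\lambda\to0$.

Write $u=p+y$, with $p=rn$ and $y\perp p$. Then $B\,dn\,du=4\,\delta(p\cdot y)\,dp\,dy$, and
$$
v'=-\beta_\lambda(|p|)\,\frac p{|p|},\qquad v'_*=-y-\big(|p|-\beta_\lambda(|p|)\big)\frac p{|p|}.
$$
By approximation, we may assume that the density of $(p,y)$ is continuous and supported in a small patch where $p,y\ne0$.

By \eqref{q}, $\frac12\le\beta_\lambda'\le1$ and $\beta'_\lambda\to1$ in $L^1_{loc}$. A radial change of variables shows that the law of $v'$ converges in $L^1$ to that of $-p$.

For $v'_*$, write $p=p_1\mathbf e_1(y)+p_2\mathbf e_2(y)$ in a smooth orthonormal frame of $y^\perp$. The measure becomes $4|y|^{-1}dy\,dp_1dp_2$. For fixed $(p_1,p_2)$, the map $y\mapsto-v'_*$ tends to the identity in $C^1$. Hence the law of $v'_*$ converges in $L^1$ to that of $-y$.
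\end{proof}

\begin{prop}\label{key}
There is $T>0$ such that, for all small $\lambda$ and all $\theta\in\Theta$,
$$
\|(I-\Pi_\theta)S_{\lambda,\theta}(T)\|_{X_k\to X_k}\le\tfrac14 .
$$
\end{prop}
\begin{proof}
All limits below are uniform in $\theta\in\Theta$, and we omit $\theta$.

\smallskip\noindent\emph{Step 1. Strong convergence.} Let $h_0=\chi(x)a(v)$, with $\chi$ smooth and $a\in L^1_k$. We claim that $S_\lambda(t)h_0\to S_0(t)h_0$ in $L^1_{x,v}(m)$, locally uniformly in $t$.

Let $h=S_0(t)h_0$, and let $(\cdot)^\delta$ denote mollification in $v$ at scale $\delta$. The error $(\partial_t-\LL_\lambda)h^\delta$ is the sum of
$$
v\cdot\nabla_xh^\delta-(v\cdot\nabla_xh)^\delta+2Q_0(M,h)^\delta-2Q_0(M,h^\delta)
$$
and $2(Q_0-Q_\lambda)(M,h^\delta)-\eps\Delta_vh^\delta$. By Lemma \ref{lin} with $Z=L^1$, both $\Nt h\Nt_k$ and $\Nt\nabla_xh\Nt_k$ are finite. So the first expression tends to $0$ in $L^1_{t,x,v}(m)$ as $\delta\to0$. The second does so as $\lambda\to0$ for fixed $\delta$. Lemma \ref{lin} now proves the claim.

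That lemma and \eqref{bil} also show that $S_{\lambda,\theta}(t)$ is Lipschitz in $\theta$ in operator norm, uniformly in $\lambda$. The convergence is therefore uniform for $\theta\in\Theta$ and for $a$ in a compact set.

\smallskip\noindent\emph{Step 2. Splitting.} Choose $R$ so that the right side of \eqref{lyap} is at most $-\frac c2\jv m$ for $|v|\ge R$. Take finitely many continuous functions $b_j\ge0$, supported in small balls centred at points $v_j$, with $\sum b_j\le1$ and with equality for $|v|\le R$. Set
$$
a_j=K^{v_j}_0,\qquad Ah=\sum_ja_j\int b_jh\,dv .
$$
The kernel of $K-A$ is $(1-\sum b_j(v))K^v+\sum b_j(v)(K^v-a_j)$. By Lemma \ref{ker}, the norms of $K^v-a_j$ on the support of $b_j$ are as small as we wish, if the balls and $\lambda$ are small. Since $\nu\ge\nu_0\jv$, the kernel of $K-A$ satisfies \eqref{lyap} with $\Lambda=0$ and a smaller $c$.

Thus $\LL_\lambda-A$ generates a semigroup $U_\lambda$ with $\|U_\lambda(t)\|\le e^{-ct}$. We may assume $\alpha_0\le c$. Duhamel's formula gives
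\begin{equation}\label{duh}
S_\lambda=U_\lambda+S_\lambda*AU_\lambda=U_\lambda+U_\lambda*AS_\lambda .
\end{equation}

\smallskip\noindent\emph{Step 3. Velocity averages.} For $\zeta\in Z$, let $\Gamma_{ij}(t)\zeta=\int b_i\,S_\lambda(t)(\zeta a_j)\,dv$. These operators commute with translations and are bounded by $Ce^{Ct}$ on $Z$ and on $L^1$. Let $Z_0\subset Z$ be the subspace of functions with mean zero. We claim that, locally uniformly in $t>0$,
\begin{equation}\label{Gam}
\limsup_{\lambda\to0}\|\Gamma_{ij}(t)\|_{Z_0\to Z}\le Ce^{-\alpha_0t}.
\end{equation}

Let $h=S_\lambda(t)(\zeta a_j)$. For $w\in\R^3$, the function $h^w=h(t,x-tw,v-w)$ solves the equation linearized around $M(\cdot-w)$. By Lemma \ref{lin} and \eqref{bil}, for $|w|\le1$,
$$
\|h^w(t)-h(t)\|_k\le C_t\big(\|a_j(\cdot-w)-a_j\|_k+|w|\big)\|\zeta\|_Z .
$$
Moreover $\tau_{tw}\Gamma_{ij}(t)\zeta=\int b_i(v-w)h^w\,dv$, and $b_i$ is uniformly continuous. Hence $\|(\tau_y-1)\Gamma_{ij}(t)\|_{Z\to Z}\to0$ as $y\to0$, uniformly in $\lambda$ and locally uniformly in $t>0$.

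Up to an arbitrarily small error in operator norm, we may therefore replace $\Gamma_{ij}(t)\zeta$ by
$$
\chi*\Gamma_{ij}(t)\zeta=(\Gamma_{ij}(t)\chi)*\zeta,
$$
where $\chi$ is a smooth probability density on $\T^3$, independent of $\lambda$. By Step 1 and \eqref{GMM}, $\Gamma_{ij}(t)\chi$ converges in $L^1(\T^3)$ to a function within $Ce^{-\alpha_0t}$ of a constant. Here $C$ does not depend on $\chi$. Convolution with a constant annihilates $Z_0$, so Young's inequality gives \eqref{Gam}.

\smallskip\noindent\emph{Step 4. Conclusion.} Let $\|h\|_k\le1$ and $F_j(t)=\int b_jU_\lambda(t)h\,dv$, so that $\|F_j(t)\|_Z\le Ce^{-ct}$.

If $\bar h=0$, then $F_j(t)\in Z_0$ and $\Pi S_\lambda(T)h=0$. By \eqref{duh},
$$
S_\lambda(T)h=U_\lambda(T)h+\sum_i\int_0^TU_\lambda(T-t)\Big[a_i\Big(F_i+\sum_j\Gamma_{ij}*F_j\Big)(t)\Big]dt .
$$
If $h=\bar h$, the $F_j(t)$ are scalars and
$$
S_\lambda(T)h=U_\lambda(T)h+\sum_j\int_0^TF_j(t)\,S_\lambda(T-t)a_j\,dt .
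$$
Use \eqref{Gam} in the first case, and Step 1 with \eqref{GMM} in the second. We obtain
$$
\limsup_{\lambda\to0}\|(I-\Pi)S_\lambda(T)\|\le C(1+T)^2e^{-\alpha_0T},
$$
with $C$ independent of $T$. Take $T$ large.
\end{proof}

\section{The nonlinear Boltzmann equation}\label{s3}

\subsection{Uniqueness and stability in finite time}
The first lemma holds on a torus or on $\R^3$, for any measurable restitution coefficient. It uses a cancellation that is classical in the homogeneous elastic theory.

\begin{lem}\label{uniq}
A real solution in the class \eqref{class} with $f_{in}\ge0$ is nonnegative. Strong solutions are unique.
\end{lem}
\begin{proof}
Let $m=\jv^2$, so that $m'+m'_*\le m+m_*$. In the class \eqref{class}, $Q_\lambda(f,f)\in L^1_{t,x,v}(m)$, so Kato's inequality applies.

Write $f=f_+-f_-$ and test with $-\mathbf 1_{f<0}\,m$. The contribution of $Q_\lambda(f_+,f_+)$ is nonpositive. At each $x$, the other collision terms give at most
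$$
\iiint B\,f_{+*}f_-\,(m'+m'_*-m)+\iiint B\,f_{-*}f_-\,m\le C\|f\|_{L^1_3}\|f_-\|_{L^1_2}.
$$
Gronwall's lemma gives $f_-=0$.

For two nonnegative solutions, let $d=f-\tilde f$ and test with $m\,\mathrm{sign}\,d$. The collision term $Q_\lambda(f+\tilde f,d)$ gives at most
$$
\frac12\iiint B\,(f+\tilde f)_*|d|\,(m'+m'_*+m_*-m)\le C\|f+\tilde f\|_{L^1_3}\|d\|_{L^1_2}.
$$
Gronwall's lemma gives $d=0$.
\end{proof}

\begin{prop}\label{fin}
Given $k>2$ and $T_0,N>0$, there are $\eta,C>0$ such that the following holds for $\lambda\in[0,1]$ and $T\le T_0$. Let $g(t,v)$ be probability densities with $\Nt g\Nt_k\le N$, and let $R=Q_\lambda(g,g)+\eps\Delta g-\partial_tg$. If $f_{in}\ge0$ and
$$
\eta':=\|f_{in}-g(0)\|_k+\int_0^T\|R\|_k\le\eta,
$$
then \eqref{eq} has a strong solution with $\Nt f-g\Nt_k\le C\eta'$. Two such solutions satisfy $\Nt f-\tilde f\Nt_k\le C\|f_{in}-\tilde f_{in}\|_k$.
\end{prop}
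\begin{proof}
The function $h=f-g$ must solve $\partial_th=\LL_{\lambda,g}h+Q_\lambda(h,h)+R$. By \eqref{bil},
$$
\int_0^T\|Q_\lambda(h,\tilde h)\|_k\le C\Nt h\Nt_k\Nt\tilde h\Nt_k .
$$
Apply Lemma \ref{lin}, the contraction principle and Lemma \ref{uniq}.
\end{proof}

\subsection{The spatially homogeneous evolution}

\begin{lem}\label{hom}
Let $k>2$, $g\in\PP_k$ and $\lambda\in[0,1]$. There is a global homogeneous solution $g^\lambda(t)$ with datum $g$, and $\Nt g^\lambda\Nt_k\le C(T,\|g\|_k)$. For $p\ge k$ and $t_0>0$:
\begin{itemize}
\item[(a)] $\sup_{t\ge t_0}\|g^\lambda(t)\|_p\le C(p,t_0,\theta(g))$;
\item[(b)] if $\lambda>0$, then $\limsup_{t\to\infty}\|g^\lambda(t)\|_p\le C_p$, independently of $g$ and $\lambda$;
\item[(c)] $(\lambda,g)\mapsto g^\lambda(t_0)$ is continuous from $[0,1]\times\PP_k$ to $L^1_p$;
\item[(d)] $g^0(t)\to M_{\theta(g)}$ in $L^1_p$ as $t\to\infty$.
\end{itemize}
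\end{lem}
\begin{proof}
For local existence, apply Proposition \ref{fin} with a smooth, time-independent reference density close to $g$, on a short interval. By \eqref{energy}, \eqref{Psi} and Lemma \ref{pov},
\begin{equation}\label{mom}
\frac d{dt}\theta(g^\lambda)\le\eps\,\big(C-c\,\theta(g^\lambda)\big),\qquad
\frac d{dt}\|g^\lambda\|_k+c\|g^\lambda\|_{k+1}\le C\|g^\lambda\|_1\|g^\lambda\|_k .
\end{equation}
This bounds $\Nt g^\lambda\Nt_k$. Thus $Q_\lambda(g^\lambda,g^\lambda)$ is integrable in time with values in $L^1_k$. The solution has a limit at any finite endpoint, so it is global.

It belongs to $L^1_{k+1}$ at almost every time. Restarting from such times shows that all moments are finite for $t>0$. Then \eqref{mom} with $p$ in place of $k$, together with $\|g^\lambda\|_{p+1}\ge\|g^\lambda\|_p^{1+1/p}$, gives (a) and (b).

For (c), mollify in $v$ the solution with parameters $(\bar\lambda,g)$. As in Step 1 of Proposition \ref{key}, its error $R$ in the equation with parameter $\lambda$ is small in $L^1_tL^1_k$, if first the mollification scale and then $|\lambda-\bar\lambda|$ are small. Proposition \ref{fin} gives continuity in $L^1_k$. Interpolation with (a) gives it in $L^1_p$.

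Finally, every energy-conserving homogeneous solution for elastic hard spheres converges to its Maxwellian in $L^1_2$ \cite{LM}. With (a), this gives (d).
\end{proof}

\begin{cor}\label{gain}
Given $p\ge k>2$, $0<t_0\le T$ and $N$, there are $\eta,C>0$ such that the following holds for $\lambda\in[0,1]$. If $g\in\PP_k$, $\|g\|_k\le N$, and $f_{in},\tilde f_{in}\in\XX_k$ are within $\eta$ of $g$, then the solutions exist on $[0,T]$ and
$$
\Nt f-\tilde f\Nt_k+\sup_{[t_0,T]}\|f-\tilde f\|_p\le C\|f_{in}-\tilde f_{in}\|_k .
$$
\end{cor}
\begin{proof}
Apply Proposition \ref{fin} around $g^\lambda$. By Chebyshev's inequality, there is a time before $t_0/2$ at which the $X_{k+1}$ norms of $g^\lambda$, $f-g^\lambda$, $\tilde f-g^\lambda$ and $f-\tilde f$ are all at most $C/t_0$ times their time integrals. Restart there with $k+1$ in place of $k$, and repeat finitely many times.
\end{proof}

The next lemma is the reason why $\lambda_0$ does not depend on the data.

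\begin{lem}\label{absorb}
For $p\ge k>2$ there is a compact set $\KK\subset\PP_p$ such that, for every $\lambda\in(0,1]$ and $g\in\PP_k$, the solution $g^\lambda$ belongs to $\KK$ at some time.
\end{lem}
\begin{proof}
Write $g$ for the solution. For $t>0$ it lies in the Schwartz class. This follows by induction from Duhamel's formula for the heat equation, Leibniz's rule for $Q_\lambda$ and Lemma \ref{hom}(a). It is also bounded below by a Gaussian, locally uniformly in $t>0$, by the Feynman--Kac formula and $\nu\le C\jv$. So, with $H=\int g\log g$ and $I=\int|\nabla g|^2/g$,
$$
\frac{dH}{dt}=-\eps I+\frac12\iiint B\,gg_*\log\frac{g'g'_*}{gg_*}.
$$
We consider only times so large that the moments below are bounded by universal constants, as Lemma \ref{hom}(b) allows.

Call a collision \emph{good} if $q'(u\cdot n)\ge\frac12$, and \emph{bad} otherwise. By \eqref{q},
\begin{equation}\label{bad}
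\frac12\int_{\rm bad}B\,dn\le\int B\,(1-q'(u\cdot n))\,dn\le C\eps|u|^{1+\gamma}.
\end{equation}

For good collisions put $J=e_\lambda q'$, so that $\log(1/J)\le4(1-q')$. Since $BJ=4qq'$, the change of variables $r\mapsto q(r)$ gives $\iiint BJ\,g'g'_*\le\iiint B\,gg_*$. Using $\log s\le Js-1+\log(1/J)$, we get
$$
\iiint_{\rm good}B\,gg_*\log\frac{g'g'_*}{gg_*}\le\iiint_{\rm bad}B\,gg_*+4\iiint B\,gg_*(1-q')\le C\eps .
$$

For bad collisions fix $(u,n)$, and put $F_u(v)=g(v)g(v-u)$ and $\varrho(u)=\int F_u\,dv$. As functions of $v$, both $g'$ and $g'_*$ are probability densities. Gibbs' inequality, applied to each of them, gives
$$
\int F_u\log\frac{g'g'_*}{gg_*}\,dv\le\int F_u\log F_u\,dv-2\varrho\log\varrho .
$$
We have $-\varrho\log\varrho\le|u|\varrho+e^{-|u|}$ and $\log F_u\le\log^+g+\log^+g_*$. By \eqref{bad}, the bad collisions contribute at most $C\eps\big(1+\int\jv^{1+\gamma}g\log^+g\big)$. The inequalities of Cauchy--Schwarz, H\"older and Sobolev give
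$$
\int\jv^{1+\gamma}g\log^+g\le C\Big(\int g^{3/2}\Big)^{1/2}\le C\|g\|_{L^3}^{3/8}\le CI^{3/8}.
$$

Altogether $dH/dt\le\eps(C-I/2)$. The entropy is bounded below because the energy is bounded. Hence $I\le2C+1$ at arbitrarily large times. We take for $\KK$ the set of $g\in\PP_p$ with $I(g)\le2C+1$ and $\|g\|_{p+1}\le C_{p+1}+1$. It is compact because $\|\nabla g\|_{L^1}\le I^{1/2}$ and $I$ is lower semicontinuous.
\end{proof}

\subsection{The trapping region}
Let $p\ge3+\gamma$, and let $\Theta\subset(0,\infty)$ be a compact interval with $\theta_*$ in its interior. Set
$$
\NN(\Theta,\delta)=\{f\in\XX_p:\ \theta(f)\in\Theta,\ \|f-M_{\theta(f)}\|_p\le\delta\}.
$$

\begin{prop}\label{trap}
Let $0<\kappa'<\kappa$. For every small enough $\delta>0$ there are $\lambda_1,\alpha,C>0$ such that, for $0<\lambda\le\lambda_1$, the set $\NN=\NN(\Theta,\delta)$ contains a homogeneous stationary solution $G_\lambda$. Data in $\NN$ generate global solutions, which satisfy \eqref{E1}--\eqref{E3} with $k=p$.
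\end{prop}
\begin{proof}
Take $T$ from Proposition \ref{key} with $k=p$, and drop the index $p$ from the norms. Let $\phi_\theta=\partial_\theta M_\theta$. If $d$ has zero total mass and momentum, then $\Pi_\theta d=\theta(d)\phi_\theta$.

Let $o_\lambda$ denote quantities that tend to $0$ with $\lambda$, uniformly on $\Theta$. We have $\|Q_\lambda(M_\theta,M_\theta)+\eps\Delta M_\theta\|=o_\lambda$. By Proposition \ref{fin}, data within a small distance $\delta$ of $M_\theta$ generate solutions on $[0,T]$ with
\begin{equation}\label{near}
\Nt f-M_\theta\Nt\le C(\delta+o_\lambda).
\end{equation}

\smallskip\noindent\emph{Step 1. Invariance.} Let $f_{in}\in\NN$ and $\theta=\theta(f_{in})$. By \eqref{energy}, \eqref{Psi} and \eqref{near},
\begin{equation}\label{drift}
\theta(f(T))=\theta+\eps T\big(V(\theta)+O(\delta)+o_\lambda\big).
\end{equation}
Since $V$ points inward at the ends of $\Theta$, we get $\theta(f(T))\in\Theta$ for small $\delta$ and $\lambda$. Duhamel's formula for $f-M_\theta$ and Proposition \ref{key} give
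$$
\|f(T)-M_{\theta(f(T))}\|\le\|(I-\Pi_\theta)(f(T)-M_\theta)\|+C\eps\le\frac\delta4+C\delta^2+o_\lambda .
$$
This is at most $\delta$ if $\delta$ is small and $\lambda$ is small depending on $\delta$. Thus $f(nT)\in\NN$ for all $n$, and the solution is global.

Put $\theta_n=\theta(f(nT))$. Fix a neighbourhood of $\theta_*$ on which $-V'\ge(\kappa+\kappa')/2$. By \eqref{drift}, for small $\delta$ and $\lambda$, $\theta_n$ lies in this neighbourhood for all $n\ge C/\eps$. This $C$ is independent of $\delta$ and $\lambda$.

\smallskip\noindent\emph{Step 2. Two solutions over one time step.} Let $f_{in},\tilde f_{in}\in\XX_p$ be within $2\delta_1$ of $M_\theta$. In this step, $o(1)$ tends to $0$ with $(\delta_1,\lambda)$. Put
$$
d=f-\tilde f,\qquad\xi=\theta(d(0)),\qquad\zeta=\|(I-\Pi_\theta)d(0)\| .
$$
We have $\partial_td=\LL_{\lambda,M_\theta}d+Q_\lambda(f+\tilde f-2M_\theta,d)$. By \eqref{near} and Lemma \ref{lin},
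$$
\Nt d-S_{\lambda,\theta}(\cdot)d(0)\Nt=o(1)\|d(0)\| .
$$
Since $\LL_{0,M_\theta}\phi_\theta=0$, also $\Nt S_{\lambda,\theta}(\cdot)\phi_\theta-\phi_\theta\Nt=o(1)$. Therefore
\begin{gather*}
\Nt d-\xi\phi_\theta\Nt\le C\zeta+o(1)|\xi|,\\
\|(I-\Pi_\theta)d(T)\|\le\big(\tfrac14+o(1)\big)\zeta+o(1)|\xi| .
\end{gather*}
By \eqref{energy},
$$
\theta(d(T))-\xi=-\frac13\int_0^T\!\!\iiint(f+\tilde f)_*\,d\;\Psi_\lambda .
$$
As $p\ge3+\gamma$, \eqref{Psi} bounds this bilinear form by $C\eps$ on $X_p\times X_p$. Replace $f+\tilde f$ by $2M_\theta$, $d$ by $\xi\phi_\theta$, and $\Psi_\lambda$ by $\eps\overline\Psi$. This gives
$$
\big|\theta(d(T))-(1+\eps TV'(\theta))\,\xi\big|\le\eps\,\big(o(1)|\xi|+C_1\zeta\big).
$$

\smallskip\noindent\emph{Step 3. Iteration.} Let $f_{in}\in\NN$ with $\delta\le\delta_1$, and let $\tilde f_{in}\in\XX_p$. Put
$$
\xi_n=|\theta(d(nT))|,\qquad\zeta_n=\|(I-\Pi_{\theta_n})d(nT)\| .
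$$
Note that $\theta_{n+1}-\theta_n=O(\eps)$. Given $\eta>0$, Step 2 shows that for small $\delta_1$ and $\lambda$, as long as $\|d(nT)\|\le\delta_1$,
\begin{equation}\label{rec}
\zeta_{n+1}\le\tfrac12\zeta_n+\eta\xi_n,\qquad
\xi_{n+1}\le\big(1+\eps TV'(\theta_n)+\eps\eta\big)\xi_n+C_1\eps\zeta_n .
\end{equation}
For small $\lambda$, the quantity $\Xi_n=\xi_n+4C_1\eps\zeta_n$ then satisfies
$$
\Xi_{n+1}\le\big(1+\eps TV'(\theta_n)+(1+4C_1)\eps\eta\big)\,\Xi_n .
$$
Fix $\eta$ so small that this factor is at most $1$ for all $\theta_n\in\Theta$, and at most $1-\eps T\kappa'$ in the neighbourhood of Step 1. This fixes $\delta_1$.

We obtain $\xi_n\le Ce^{-\kappa'\eps Tn}\|d(0)\|$. The first inequality of \eqref{rec} gives the same bound for $\zeta_n$. Hence
\begin{equation}\label{pair}
\|d(nT)\|\le C_2e^{-\kappa'\eps Tn}\|d(0)\|,
\end{equation}
with $C_2\ge1$ independent of $\delta$ and $\lambda$. By induction, \eqref{pair} holds for all $n$ whenever $\|d(0)\|\le\delta_2:=\delta_1/C_2$.

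\smallskip\noindent\emph{Step 4. Conclusion.} Take $\delta\le\delta_2$. Any two points of $\NN$ are joined, through Maxwellians of $\NN$, by a bounded number of steps of length at most $\delta_2$. So \eqref{pair} holds for all pairs in $\NN$, with a larger constant. Proposition \ref{fin} covers the intermediate times, and \eqref{E3} follows.

For $\tilde f=\tau_yf$, Step 2 applies at each $n$ and $\xi_n=0$. Thus $\zeta_{n+1}\le\zeta_n/2$, and \eqref{transl} gives \eqref{E2}.

A power of the time-$T$ map is a contraction of the closed set $\NN\cap\PP_p$. The time-$T$ map therefore has a fixed point $G_\lambda$ there. For small $s$, the value at time $s$ of the solution issued from $G_\lambda$ is also a fixed point, and is within $\delta_2$ of $G_\lambda$. By \eqref{pair} it equals $G_\lambda$. Thus $G_\lambda$ is stationary, and \eqref{E1} is a case of \eqref{E3}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
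Let $p=\max(k,3+\gamma)$. Interiors of the sets $\NN$ are taken in $\XX_p$.

\smallskip\noindent\emph{Step 1. Choice of $\lambda_0$.} Take $\KK$ from Lemma \ref{absorb}, and an interval $\Theta_0$ containing $\theta_*$ and $\theta(\KK)$ in its interior. Let $\NN_0=\NN(\Theta_0,\delta)$ and $\lambda_1$ be given by Proposition \ref{trap}.

By Lemma \ref{hom}(d), the elastic solution issued from any point of $\KK$ enters the interior of $\NN_0$. By Lemma \ref{hom}(c) and compactness, there is $\lambda_0\le\lambda_1$ such that the same is true for all $\lambda\le\lambda_0$. By Lemma \ref{absorb}, for $0<\lambda\le\lambda_0$, every homogeneous solution enters the interior of $\NN_0$. It then converges to $G_\lambda$.

This proves the uniqueness of $G_\lambda$. Applying Proposition \ref{trap} with $\Theta$ and $\delta$ arbitrarily small shows that $G_\lambda\to M_{\theta_*}$. This proves (i).

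\smallskip\noindent\emph{Step 2. Uniformity in $\lambda$.} Fix $g\in\PP_k$. For each $\bar\lambda\in[0,\lambda_0]$, there are a time $\bar t>0$ and a set $\NN$ as in Proposition \ref{trap} whose interior contains $g^{\bar\lambda}(\bar t)$. For $\bar\lambda>0$, take $\NN_0$. For $\bar\lambda=0$, use Lemma \ref{hom}(d) and an interval $\Theta$ that also contains $\theta(g)$ in its interior.

For positive $\lambda\le\lambda_0$ near $\bar\lambda$, Proposition \ref{trap} applies to $\NN$. By Lemma \ref{hom}(c), $\NN$ contains a ball of fixed radius around $g^\lambda(\bar t)$. Finitely many of these neighbourhoods cover $[0,\lambda_0]$. Corollary \ref{gain} thus gives one $\eta>0$ such that $\|f_{in}-g\|_k\le\eta$ implies $f(\bar t)\in\NN$ for the relevant pair $(\bar t,\NN)$.

Corollary \ref{gain} on $[0,\bar t]$, followed by Proposition \ref{trap}, gives global existence and \eqref{E3}. Applying the corollary to $f$ and $\tau_yf$, and using \eqref{transl}, gives \eqref{E2} in the same way.

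For \eqref{E1}, it suffices to bound $\|f(\bar t)-G_\lambda\|_p$ and $\sup_{[0,\bar t]}\|f-G_\lambda\|_k$ by $C\|f_{in}-G_\lambda\|_k$. If $f_{in}$ is close to $G_\lambda$, this is Corollary \ref{gain} around $G_\lambda$. Otherwise it holds because both quantities are bounded.\qed

\subsection{Proof of Theorem \ref{large}}\label{gauss}
Let $m_t=\exp\big(b(1-\frac t{2T})\jv^2\big)$. If $\eps T(24+16b)\le1$, then
$$
\partial_tm_t+\eps\Delta m_t\le-\frac b{4T}\jv^2m_t\qquad\text{on }[0,T].
$$
For an interval $J=[t_1,t_2]\subset[0,T]$, put
$$
[h]_J=\sup_J\|h\|_{X(m_t)}+\int_J\|h\|_{X(\jv^2m_t)}\,dt .
$$
Suppose $(\partial_t+v\cdot\nabla_x-\eps\Delta_v)h=\sigma$. The majorant argument of Lemma \ref{lin}, with $K=\nu=0$, gives the first inequality below. The second follows from \eqref{bil} and the Cauchy--Schwarz inequality:
\begin{equation}\label{G}
\begin{gathered}
{[h]_J}\le C\Big(\|h(t_1)\|_{X(m_{t_1})}+\int_J\|\sigma\|_{X(m_t)}\Big),\\
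\int_J\|Q_\lambda(h,\tilde h)\|_{X(m_t)}\le C|J|^{1/2}[h]_J[\tilde h]_J .
\end{gathered}
\end{equation}
By contraction, \eqref{G} gives local existence for all data in $X(m_0)$. This works for any measurable restitution coefficient, and also on $\R^3$ with $Z=L^1\cap L^\infty$.

Now let $M$ be the limit of $F$, and let $\eta$ be the radius given by Theorem \ref{main} for $g=M$. Choose $T$ with $\|F(T)-M\|_k<\eta/2$. Choose $b$ so that $F$ is bounded in $X(e^{2b\jv^2})$ on $[0,T]$.

Let $F^\delta$ be the mollification of $F$ at scale $\delta$ in $x$ and $\delta^2$ in $v$. Since $F$ is continuous in $x$, we have $F^\delta(t)\to F(t)$ in $X(\jv^2m_0)$ for each $t$. The error made by $F^\delta$ in \eqref{eq} is the sum of three terms:
\begin{itemize}
\item a commutator with $v\cdot\nabla_x$, which is $O(\delta)$;
\item $Q_0(F,F)^\delta-Q_0(F^\delta,F^\delta)$;
\item $(Q_0-Q_\lambda)(F^\delta,F^\delta)-\eps\Delta_vF^\delta$.
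\end{itemize}
In $L^1(0,T;X(m_0))$, the first two tend to $0$ with $\delta$. The third tends to $0$ with $\lambda$ for fixed $\delta$.

The norms $[F^\delta]_{[0,T]}$ are bounded. Split $[0,T]$ into finitely many short intervals, independent of $\delta$ and $\lambda$, and solve for $f-F^\delta$ on each by contraction, using \eqref{G}. For small $\delta$ and then small $\lambda$, the solution exists on $[0,T]$ and $\|f(T)-M\|_k<\eta$. Theorem \ref{main} applies from time $T$.\qed

\subsection{Proof of Theorem \ref{box}}
The constants in Proposition \ref{fin} and Corollary \ref{gain} do not depend on $L$. Put
$$
g_n=\bar f(n),\qquad D_n=\sup_y\|f(n)-\tau_yf(n)\|_{k+1}.
$$
By Corollary \ref{gain}, $\|g_1\|_{k+1}$ is bounded and $D_1\le C\|f_{in}-\bar f_{in}\|_k$.

Take $\theta_1$ large. By \eqref{mom} and Lemma \ref{hom}(a), in unit time the homogeneous flow maps $\{\theta(g)\le\theta_1\}$ into
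$$
\{\theta(g)\le\theta_1-1,\ \|g\|_{k+1}\le N_1-1\}
$$
for some $N_1$. We may assume $\theta(g_1)\le\theta_1$ and $\|g_1\|_{k+1}\le N_1$.

Suppose these two bounds hold for $g_n$, and that $D_n$ is small. On $[n,n+1]$, $f$ stays within $CD_n$ in $X_{k+1}$ of the homogeneous solution issued from $g_n$. So the two bounds hold for $g_{n+1}$.

The difference $d=f-\tau_yf$ has zero mean in $x$. It solves the equation $(\partial_t+v\cdot\nabla_x-\eps\Delta_v)d=\sigma$ with $\|\sigma\|_k\le CD_n$. For the fundamental solution of this equation at time $s$, the position conditioned on the velocity is Gaussian with covariance $\frac16\eps s^3\,\mathrm{Id}$. Its periodization tends to the uniform law in $L^1$ as $L\to0$. Hence, for fixed $s\in(0,\frac12]$,
$$
\|d(n+s)\|_k\le\big(o_{L\to0}(1)+Cs\big)D_n .
$$
Corollary \ref{gain} gives $\|d(n+1)\|_{k+1}\le C\|d(n+s)\|_k$, with $C$ independent of $s$. Choosing $s$ and then $L_0$ small, we get $D_{n+1}\le D_n/2$. Induction on $n$ and \eqref{transl} finish the proof.\qed

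\section{Blow-up in the whole space}\label{s4}

We prove Theorem \ref{blow}. Let $f$ be a strong solution on $[0,T]$, $T\le1$. It is symmetric by Lemma \ref{uniq}. Constants depend only on $E$, $c_0$ and $\eps$. We write
$$
\rho=\int f\,dv,\qquad z=v\cdot\hat x,\qquad v_\perp=v-z\hat x,\qquad w=|v_\perp|,
$$
so that $v\cdot\nabla_xz=w^2/|x|$. Triple integrals are over $(0,T)\times\R^3_x\times\R^3_v$.

\subsection{The dissipation controls the tangential velocity}
The function $\omega(s)=s^4/(1+s)$ is convex and increasing. By \eqref{inel}, $\Psi_\lambda(u)\ge c\,\omega(|u|)$. By symmetry, the mean velocity at $x$ is parallel to $x$. Jensen's inequality therefore gives
$$
\int f_*\,\omega(|v-v_*|)\,dv_*\ge\rho\,\omega(w).
$$
From \eqref{energy} we obtain
\begin{equation}\label{diss}
\sup_{[0,T]}\iint f\jv^2+\iiint f\int f_*\Psi_\lambda(u)\,dv_*+\iiint\rho f\,\omega(w)\le C .
\end{equation}
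This gives little information where $\rho$ is small. Those regions require a second estimate.

\subsection{A dispersion estimate}

\begin{lem}\label{mor}
We have $\displaystyle\iiint_{w\ge1}f\,\frac{w^3}{|x|}\le C$.
\end{lem}
\begin{proof}
Put $W=(1+w^2)^{1/2}$ and $A=\arctan(z/W)=\arcsin(z/\jv)$. We use the multiplier
$$
\varphi=\varphi_1+\frac{zw^2}{2\jv^2},\qquad\varphi_1=\frac12\big(zW+\jv^2A\big).
$$
It satisfies $|\varphi|\le C\jv^2$.

\smallskip\noindent\emph{Step 1. Transport.} Differentiating in $z$ at fixed $|v|$ gives
\begin{equation}\label{pos}
v\cdot\nabla_x\varphi=\frac{w^2}{|x|}\Big(W+\frac{w^2-2z^2}{2\jv^2}\Big)\ge\frac{w^2(W-1)}{|x|}\ge0 .
\end{equation}

\smallskip\noindent\emph{Step 2. Collisions.} We have $\nabla_v\varphi_1=Av+W\hat x$ and
$$
\nabla_v^2\varphi_1=A\,\mathrm{Id}+\frac1{\jv^2}\Big(zW\,\hat x\otimes\hat x+W(\hat x\otimes v_\perp+v_\perp\otimes\hat x)-\frac zW\,v_\perp\otimes v_\perp\Big).
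$$
It follows that $\nabla_v^2\varphi$ is bounded and Lipschitz in $v$, uniformly in $x$. On the axis $v_\perp=0$, the Hessian of the second term of $\varphi$ is $\frac z{1+z^2}(\mathrm{Id}-\hat x\otimes\hat x)$. So the full Hessian is scalar there:
$$
\nabla_v^2\varphi(x,z\hat x)=\mu\,\mathrm{Id},\qquad\mu=\arctan z+\frac z{1+z^2}.
$$

Fix a collision, and let $z,w,\mu$ refer to $v$. The four velocities lie in the ball with diameter $[v,v_*]$. On this ball, the Hessian of $\varphi-\frac\mu2|\cdot|^2$ is bounded by $C\min(1,w+|u|)$. Taylor's formula at the centre of the ball and conservation of momentum give
$$
|\varphi'+\varphi'_*-\varphi-\varphi_*|\le C(1-e_\lambda^2)(u\cdot n)^2+C|u|^2\min(1,w+|u|).
$$
Separating the cases $w\le|u|$ and $w>|u|$, we see that
$$
|u|^3\min(1,w+|u|)\le C\big(\omega(|u|)+\omega(w)\big).
$$
By \eqref{diss}, we conclude that $\big|\iiint Q_\lambda(f,f)\,\varphi\big|\le C$.

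\smallskip\noindent\emph{Step 3. Conclusion.} Testing \eqref{eq} with $\varphi$ gives
$$
\iiint f\,v\cdot\nabla_x\varphi=\Big[\iint f\varphi\Big]_0^T-\eps\iiint f\Delta_v\varphi-\iiint Q_\lambda(f,f)\,\varphi\le C .
$$
With \eqref{pos}, this proves the lemma.

To justify the identity, multiply $\varphi$ by radial cutoffs to $\delta\lesssim|x|\lesssim R$ and $|v|\lesssim N$. The error near $x=0$ is $O(\delta^2)$ by \eqref{class}. The error near $|x|=R$ is $O(N/R)$. Let $\delta\to0$, then $R\to\infty$, then $N\to\infty$. The transport term converges by monotone convergence. The other terms converge by dominated convergence, since $Q_\lambda(f,f)\in L^1_{t,x,v}(\jv^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{blow}}
We bound $\iiint fw^2/|x|$ on three regions. Let $R>0$. On $|x|>R$, the integral is at most $CT/R$.

On $|x|<R$, $w\le1$, we have $w^4\le2\omega(w)$. The Cauchy--Schwarz inequality and \eqref{diss} bound the integral by
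$$
\Big(2\iiint\rho f\,\omega(w)\Big)^{1/2}\Big(T\int_{|x|<R}\frac{dx}{|x|^2}\Big)^{1/2}\le C(TR)^{1/2}.
$$

On $|x|<R$, $w>1$, we have $w^3\le2\omega(w)$. We also have $\rho\,(\rho+|x|^{-1})^{-2}\le|x|$. H\"older's inequality, \eqref{diss} and Lemma \ref{mor} bound the integral by
$$
\Big(\iiint_{w>1}\Big(\rho+\frac1{|x|}\Big)fw^3\Big)^{2/3}
\Big(\int_0^T\!\!\int_{|x|<R}\frac{\rho\,dx\,dt}{|x|^3(\rho+|x|^{-1})^2}\Big)^{1/3}\le C(TR)^{1/3}.
$$

With $R=\sqrt T$, we obtain
$$
\iiint f\,\frac{w^2}{|x|}\le C_*\sqrt T .
$$
Now test \eqref{eq} with the collision invariant $z$, using the same cutoffs. For $t\le T$,
$$
\iint f(t)\,z\le\iint f_{in}\,z+C_*\sqrt T .
$$
The continuity equation gives $\frac d{dt}\iint f|x|=\iint fz$. Hence
$$
0\le\iint f(T)\,|x|\le\iint f_{in}\,(|x|+Tz)+C_*T^{3/2},
$$
which contradicts \eqref{crit}.

Finally, let $f_{in}=\ell^{-3}f_1(x/\ell,v)$. Its mass and energy do not depend on $\ell$. A local strong solution exists by \eqref{G} and Lemma \ref{uniq}. Put $I_1=\iint f_1|x|$ and $P_1=-\iint f_1z>0$, and take $T=2\ell I_1/P_1$. The left side of \eqref{crit} is then $-\ell I_1+O(\ell^{3/2})$, which is negative for small $\ell$.\qed

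\end{document}
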